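\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\baselineskip=14pt

\title[The obstructions to smooth rigidity]{The obstructions to smooth rigidity for Anosov flows with normal forms}
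\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We explain how a conjugacy between transitive Anosov flows can fail to be smooth. The dimension and the codimension are arbitrary, and the flows need not be generic, contact or volume preserving. We assume that their strong foliations admit polynomial normal forms. We show that the graph of the conjugacy lies in a smooth submanifold which is canonical to infinite order. It follows that either the conjugacy is $C^\infty$, or, on an open dense set, the flow preserves a smooth foliation tangent to $E^s\oplus E^u$ or is locally homogeneous along a smooth foliation. Conversely, every foliation of the first kind produces non-smooth conjugacies. For flows with one non-resonant periodic orbit this gives a necessary and sufficient condition for local rigidity.
\end{abstract}

\maketitle

\section{Introduction}

In this paper ``smooth'' means $C^\infty$, and flows are smooth and live on closed connected manifolds. A flow $\phi^t\colon M\to M$ with generator $X$ is {\it Anosov} if there is an invariant splitting $TM=E^s\oplus\R X\oplus E^u$ such that $D\phi^t$ contracts $E^s$ and expands $E^u$ exponentially. A homeomorphism $h\colon M_1\to M_2$ is a {\it conjugacy} between $\phi_1^t$ and $\phi_2^t$ if $h\circ\phi_1^t=\phi_2^t\circ h$. By the Livshits theorem, an orbit equivalence between transitive Anosov flows can be corrected to a conjugacy exactly when it preserves the periods~\cite[Theorem~19.2.9]{KH}. So to ask whether conjugacies are smooth is to ask whether the periods determine the flow.

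The answer is negative for constant roof suspensions. Feldman and Ornstein showed that it is positive for contact flows in dimension three~\cite{FO}. In~\cite{GRH1} Gogolev and Rodriguez Hertz proposed that rigidity is the rule, and proved that conjugacies are $C^1$ for an open and dense set of volume preserving codimension one flows. They went on to treat all volume preserving flows in dimension three~\cite{GRH2} and bunched contact flows~\cite{GRH3}. With Leguil they showed that in dimension three a conjugacy is smooth unless it swaps the SRB measures or one of the strong foliations is $C^1$~\cite{GLRH}; see also~\cite{GL, GS}. Each of these results needs low dimension, a contact form, or a genericity assumption. For expanding maps, by contrast, there is a structure theorem which attributes failure of rigidity to a smooth invariant fibration~\cite{GRH4}. Our purpose is to prove a structure theorem for flows.

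We call an Anosov flow {\it tame} if its stable and unstable foliations admit polynomial normal forms; the definition is recalled in Section~\ref{sec_nf}. All three-dimensional Anosov flows are tame. So are all $C^1$ small perturbations of algebraic Anosov flows and of strictly $1/4$-pinched geodesic flows, and all smooth time changes of these. The invariant foliations of a tame flow may be merely H\"older.

Two kinds of smooth invariant structures will appear.

A {\it sliding foliation} for $\phi^t$ is a smooth invariant foliation of positive dimension, defined on a non-empty open invariant set, whose leaves are nowhere tangent to $X$. Note that for a transitive flow every such set is dense.

The flow is {\it leafwise homogeneous} if a non-empty open invariant set $\Omega$ carries a smooth foliation $\cG$ with the following properties. The leaves are unions of orbits and have dimension at least two. Each leaf is equipped with a locally constant sheaf of finite dimensional Lie algebras of vector fields, which is transitive on the leaf and contains $X$ as a central element. Finally, for some $m$, these vector fields are determined by their $m$-jets, and the $m$-jets form a smooth vector bundle over $\Omega$. When $\dim\cG=\dim M$ this says that $\Omega$ is locally a homogeneous space of a Lie group, and that the flow is a central one-parameter subgroup.

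\begin{theorem}
\label{thm_main}
Let $\phi_1^t\colon M_1\to M_1$ and $\phi_2^t\colon M_2\to M_2$ be tame transitive Anosov flows which are conjugate via a homeomorphism $h$. Then at least one of the following holds:
\begin{enumerate}
\item $h$ is a $C^\infty$ diffeomorphism;
\item $\phi_1^t$ has a sliding foliation;
\item $\phi_1^t$ is leafwise homogeneous.
\end{enumerate}
\end{theorem}

The last two alternatives refer to $\phi_1^t$ alone. The second covers constant roof suspensions and is the mechanism behind de la Llave's example~\cite{dlL}. The model for the third is given by the quasi-Fuchsian flows of Ghys~\cite{Gh}; their non-smooth conjugacies are discussed in~\cite{GLRH}, where the observation is credited to Ceki\'c and Paternain. The second alternative always destroys rigidity.

\begin{theorem}
\label{thm_slide}
Let $\phi^t$ be a transitive Anosov flow with a sliding foliation $\cF$. Then $\phi^t=\phi_0^t$ belongs to a smooth family of flows $\phi_s^t$ which are all conjugate to $\phi^t$, but are not $C^1$ conjugate to it when $s\ne0$. If $\phi^t$ preserves a smooth volume and $\dim\cF\ge2$, then the family can be chosen to preserve this volume.
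\end{theorem}

For example, the geodesic flow of a hyperbolic manifold of dimension at least three has volume preserving perturbations which are conjugate to it, but not smoothly.

A condition at a single periodic orbit removes the third alternative and gives a global description of the conjugacy. The {\it multipliers} of a periodic orbit are the eigenvalues of its linearized Poincar\'e map. Call a finite set $\cM$ of multipliers {\it non-resonant} if
$$
\lambda\lambda'\mu_1\cdots\mu_j\notin\cM\cup\{1\}
$$
whenever $j\ge0$, $\lambda,\lambda',\mu_1,\dots,\mu_j\in\cM$ (repetitions are allowed) and all $|\mu_i|>1$. Only finitely many $j$ matter, so every set close to a non-resonant one is non-resonant.

\begin{theorem}
\label{thm_nonres}
In the setting of Theorem~\ref{thm_main}, assume that for some periodic orbit $\gamma$ the multipliers of $\gamma$ and of $h(\gamma)$ together form a non-resonant set. Then there are smooth invariant foliations $\cF_i$ of $M_i$, $i=1,2$, possibly by points, such that $T\cF_i\subset E_i^s\oplus E_i^u$, $h(\cF_1)=\cF_2$, and $h$ induces $C^\infty$ diffeomorphisms between the local leaf spaces.
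\end{theorem}

Say that $\phi^t$ is {\it locally rigid} if every conjugacy to a sufficiently $C^1$ close flow, which takes each periodic orbit to its continuation, is smooth.

\begin{corollary}
\label{cor_local}
Let $\phi^t$ be a transitive Anosov flow such that all $C^1$ close flows are tame. Assume that the multipliers of one of its periodic orbits are non-resonant. Then $\phi^t$ is locally rigid if and only if it has no sliding foliation.
\end{corollary}

We give two more applications. In the first, the second flow need not preserve a contact form or a volume.

\begin{corollary}
\label{cor_geod}
Let $g$ be a metric with sectional curvatures in $(-4,-1]$ on a closed manifold of odd dimension $n\ge3$. Its geodesic flow admits a non-smooth conjugacy to a tame Anosov flow if and only if $g$ has constant curvature.
\end{corollary}

The second applies, in particular, to the logarithms of the Jacobians of dissipative diffeomorphisms. It should be compared with the codimension one results of~\cite{GRH5}.

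\begin{corollary}
\label{cor_diffeo}
Let $A$ be a hyperbolic automorphism of $\T^n$ such that $|\lambda\lambda'|\notin\{1,|\lambda''|\}$ for all eigenvalues $\lambda,\lambda',\lambda''$. Let $f_1$ and $f_2$ be smooth diffeomorphisms, sufficiently $C^1$ close to $A$, and let $h\circ f_1=f_2\circ h$ be a conjugacy. Assume that smooth functions $\rho_1$ and $\rho_2$ have the same sums over corresponding periodic orbits, and that $\rho_1$ is not cohomologous to a constant. Then either $h$ is $C^\infty$, or $f_1$ preserves a smooth foliation of $\T^n$ of dimension strictly between $0$ and $n$.
\end{corollary}

\begin{remark}
We do not know how to remove tameness from Theorem~\ref{thm_main}. In particular, it does not contain the results of~\cite{GRH1}, which have no such assumption. We also do not classify leafwise homogeneous flows, and we do not claim that all of them fail to be rigid.
\end{remark}

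The matching functions of~\cite{GRH1} are relations $\rho^1(x)=\rho^2(h(x))$, and they are produced there from $C^1$ holonomies. We consider all smooth relations $\psi(x,h(x))=0$ instead. Our main tool, the Graph Theorem, says that such relations always exist and cut out a smooth correspondence $Z\subset M_1\times M_2$. It takes the place of the Subbundle Theorem of~\cite{GRH1}. The alternatives of Theorem~\ref{thm_main} then come from the local geometry of the two projections of $Z$.

The Graph Theorem is a version of Journ\'e's lemma~\cite{J} for a fractal set, and we prove it by a Campanato type iteration. Related extension results for invariant sets are due to Nicol and T\"or\"ok~\cite{NT} and to Bonatti and Crovisier~\cite{BC}. In the study of $Z$ we borrow finite non-degeneracy and Segre chains from CR geometry~\cite{BER}, as well as the argument of Gromov's open-dense theorem~\cite{Gr}.

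\subsection{Organization}
Section~\ref{sec_prelim} recalls normal forms, states the Graph Theorem and sets up a calculus along the graph of $h$. Theorem~\ref{thm_main} is deduced in Section~\ref{sec_main}, and the remaining results in Section~\ref{sec_app}. The Graph Theorem is proved in Section~\ref{sec_graph}.

\section{Preliminaries}
\label{sec_prelim}

We write $W^s$, $W^u$, $W^{0s}$ and $W^{0u}$ for the strong and weak foliations. The weak leaves of a transitive Anosov flow are dense. A conjugacy preserves all four foliations and is bi-H\"older~\cite{KH}.

\subsection{Normal forms}
\label{sec_nf}

Let $k_u=\dim E^u$. We say that $W^u$ {\it admits polynomial normal forms} if there are a real algebraic group $G$, acting algebraically on $\R^{k_u}$ by polynomial maps of bounded degree, and a family $\cH$ of smooth diffeomorphisms $H\colon\R^{k_u}\to W^u(H(0))$, called {\it charts,} such that
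\begin{enumerate}
\item $\cH$ is compact in $C^\infty(\R^{k_u},M)$, and every point of $M$ is the center $H(0)$ of a chart;
\item $\tilde H^{-1}\circ\phi^t\circ H\in G$ whenever $H,\tilde H\in\cH$ and $\phi^t$ takes the image of $H$ to the image of $\tilde H$.
\end{enumerate}
The definition for $W^s$ is the same, and the flow is tame if both foliations admit polynomial normal forms.

There are two standard sufficient conditions, and both are $C^1$ open. If for some $t>0$ the norm of $D\phi^t|_{E^u}$ is everywhere smaller than the square of its conorm, then normal forms exist and $G$ is the affine group; see~\cite[Section~2.3]{GRH3}. This covers $k_u=1$ and strictly $1/4$-pinched geodesic flows. If the Mather spectrum on $E^u$ lies in a sufficiently small neighborhood of a given finite set of circles, then normal forms exist and $G$ is generated by translations and sub-resonance polynomials~\cite{GK, KS, K}. This covers perturbations of algebraic flows. Finally, the unstable leaves of a time change are smooth graphs, in the flow direction, over the original leaves. Moving the charts to these graphs shows that tameness survives time changes.

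\subsection{The graph of the conjugacy and the Graph Theorem}

From now on, except in the proof of Theorem~\ref{thm_slide}, $\phi_1^t$ and $\phi_2^t$ are tame transitive Anosov flows with generators $X_1$ and $X_2$, conjugate via $h$. Let $p_i\colon M_1\times M_2\to M_i$ be the projections and put
$$
\Lambda=\{(x,h(x)):x\in M_1\},\qquad F^t=\phi_1^t\times\phi_2^t,\qquad X=(X_1,X_2).
$$
The flow $F^t$ preserves $\Lambda$ and is transitive on it. For $z=(x,y)\in\Lambda$ let $W^u(z)=W_1^u(x)\times W_2^u(y)$. The {\it unstable slice} $\Lambda^u(z)=\Lambda\cap W^u(z)$ is the graph of $h|_{W^u_1(x)}$. Stable slices are defined in the same way.

\begin{theorem}[Graph Theorem]
\label{thm_graph}
There are continuous invariant subbundles $T^s\subset E_1^s\oplus E_2^s$ and $T^u\subset E_1^u\oplus E_2^u$ over $\Lambda$ such that, with $T=T^s\oplus\R X\oplus T^u$,
\begin{enumerate}
\item $Dp_i(T)=TM_i$, $i=1,2$;
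\item near each of its points $\Lambda$ is contained in a smooth submanifold $Z$ with $TZ=T$ along $\Lambda$;
\item a smooth function on $Z$ which vanishes on an open subset of $\Lambda$ vanishes there to infinite order;
\item each slice $\Lambda^u(z)$ is contained in a smooth submanifold $Z^u(z)\subset W^u(z)$ tangent to $T^u$, we have $F^tZ^u(z)=Z^u(F^tz)$, and item~3 also holds for the pair $\Lambda^u(z)\subset Z^u(z)$.
\end{enumerate}
\end{theorem}

Note that $T$ does not contain $(X_1,0)$. So $Z$ has positive codimension however rough $h$ is.

\subsection{Calculus along the graph}

By item~3 any two choices of $Z$ are tangent to infinite order along $\Lambda$, and $F^t(Z)$ is again such a choice. Hence every object at a point of $\Lambda$ which is built from a jet of $Z$ is well defined and $F^t$-invariant. We always take $Z$ to be a union of local orbits of $F^t$ (intersect it with a transversal and flow), and so small that both $p_i|_Z$ are submersions. Then
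$$
K_1=\ker D(p_2|_Z),\qquad K_2=\ker D(p_1|_Z)
$$
are smooth integrable distributions on $Z$ of the same rank $k$. Along $\Lambda$ we also regard $K_i$ as a continuous subbundle of $TM_i$. By the form of $T$ we have
\begin{equation}
\label{eq_K}
K_i=K_i^s\oplus K_i^u,\qquad K_i^s\subset E_i^s,\quad K_i^u\subset E_i^u.
\end{equation}
If $k=0$, then $Z$ is locally the graph of a diffeomorphism, and $h$ is a smooth diffeomorphism.

A function, section or subbundle over an open subset of $\Lambda$ is {\it regular} if locally it is the restriction of a smooth one on $Z$. By item~3, regular functions have well defined regular derivatives along $T$. Thus {\it identities which hold on an open subset of $\Lambda$ can be differentiated along $Z$,} and we will do so freely. In particular, brackets of regular sections of $T$ make sense.

If a regular bundle map has constant rank on an open subset of $\Lambda$, then by Cramer's rule its kernel and image are regular there, and regular sections of the image have local regular lifts. If the bundle map is invariant, then its rank is maximal on an open invariant set. This set is dense and contains every dense orbit.

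\begin{lemma}
\label{lemma_descent}
The following holds over any open subset of $\Lambda$, and also with the indices $1$ and $2$ exchanged.
\begin{enumerate}
\item If $\psi$ is regular and $d\psi|_{K_2}=0$, then $\bar\psi(x)=\psi(x,h(x))$ is smooth and $d\psi=d\bar\psi\circ Dp_1$.
\item Let $E$ be a smooth vector bundle over $M_1$. A regular subbundle of $p_1^*E$ whose regular sections are closed under differentiation along $K_2$ is a smooth subbundle of $E$.
\item If a regular subbundle $\cD\subset T$ contains $K_2$ and is closed under brackets, then $Dp_1(\cD)$ is smooth and integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
Use coordinates $(x,y')$ on $Z$, with $x\in M_1$ and $y'\in\R^k$, so that $K_2$ is spanned by $\partial_{y'}$. In item~1 every derivative of $\psi$ which involves $y'$ vanishes on $\Lambda$. Therefore the Taylor polynomial of $\psi$ at $z\in\Lambda$ depends on $x$ only. If $\beta$ is a H\"older exponent of $h$, then the remainder of order $d$ at $\tilde z\in\Lambda$ is $O(|\tilde x-x|^{\beta d})$. Taking $\beta d>1$ we see that $\bar\psi$ is differentiable, with derivative $\partial_x\psi$. The same applies to $\partial_x\psi$, and so on.

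For item~2, trivialize $E$ and apply item~1 to the resulting map to the Grassmannian. In item~3, taking the bracket with $\partial_{y'}$ is differentiation along $K_2$, so $Dp_1(\cD)$ is smooth by item~2. Its smooth sections, written in the coordinates $(x,y')$, are sections of $\cD$. Hence it is involutive.
\end{proof}

\section{Proof of Theorem~\ref{thm_main} on the three alternatives}
\label{sec_main}

Assume that $h$ is not a smooth diffeomorphism, so that $k\ge1$, and that $\phi_1^t$ has no sliding foliation. We will show that $\phi_1^t$ is leafwise homogeneous.

\subsection{Non-degeneracy of the correspondence}
Locally $Z$ is a graph $y''=\Phi(x,y')$, where $y=(y',y'')$ are coordinates on $M_2$ and $y'\in\R^k$. Then $K_1=\ker\partial_x\Phi$. Let
$$
C_1=\bigcap_{|\alpha|\le k}\ker\partial_{y'}^\alpha\partial_x\Phi\subset K_1,
$$
and define $C_2\subset K_2$ symmetrically.

\begin{lemma}
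\label{lemma_char}
On an open dense subset of $\Lambda\cap Z$ we have $C_1=0$, and $C_2$ is locally a smooth subbundle of $TM_2$.
\end{lemma}

\begin{proof}
Let $K^j$ be the intersection of the kernels with $|\alpha|\le j$. On an open dense set $K^0,\dots,K^{k+1}$ have locally constant ranks, and since $K^0$ has rank $k$, locally $K^j=K^{j+1}$ for some $j\le k$. Let $v$ be a regular section of $K^j$. Differentiating $\partial_{y'}^\alpha\partial_x\Phi\cdot v=0$ shows that $\partial_{y'}v$ is again a section of $K^j$. By Lemma~\ref{lemma_descent}, $K^j$ is smooth. For its smooth sections $v(x)$ the identity $\partial_x\Phi\cdot v(x)=0$ can be differentiated in $y'$ any number of times. Hence $K^j=C_1$. The same argument applies to $C_2$.

Now let $v$ and $w$ be smooth local vector fields on $M_1$ with values in $K_1$. Differentiating $\partial_x\Phi\cdot v=0$ along $w$, and $\partial_x\Phi\cdot w=0$ along $v$, we find that $[v,w]$ also has values in $K_1$. So the span of all such fields is an invariant smooth integrable distribution on the open set where its dimension is maximal. By~\eqref{eq_K} it does not contain $X_1$. There is no sliding foliation, so this span is zero, and $C_1=0$.
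\end{proof}

\subsection{The foliation \texorpdfstring{$\cG$}{G}}
Let $\cD^j\subset T$ be spanned by the brackets of length at most $j$ of $X$ and of sections of $K_1$ and $K_2$. Choose $j$ so that $\cD^j$ and $\cD^{j+1}$ have the same maximal rank. On an open invariant set $\cD=\cD^j=\cD^{j+1}$ is regular and closed under brackets. By Lemma~\ref{lemma_descent}, $Dp_1(\cD)$ is tangent to a smooth foliation $\cG$. It contains $K_1\oplus\R X_1$, so $\dim\cG\ge2$.

Let $\theta$ be a local submersion which defines $\cG$. Since $d\theta$ vanishes on $K_1$, Lemma~\ref{lemma_descent} shows that $\theta\circ h^{-1}$ is a smooth submersion on $M_2$. So there are local coordinates $(x,\theta)$ on $M_1$ and $(y,\theta)$ on $M_2$ such that $h$ preserves $\theta$, $X_1=\partial/\partial x^1$ and $X_2=\partial/\partial y^1$. The map $(x,\theta_1,y,\theta_2)\mapsto(x,\theta_1,y,\theta_1)$ fixes $\Lambda$ and $T$, and we replace $Z$ by its image under this map. Now $Z$ is a smooth family of submanifolds $Z_\theta$ of the $(x,y)$-space. They are tangent to $K_1$, $K_2$ and $X$, and $TZ_\theta=\cD$ along $\Lambda$.

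By a {\it symmetry} of $Z_\theta$ we mean a pair of vector fields $V_1(x)$, $V_2(y)$, with coefficients independent of $x^1$ and $y^1$, such that $(V_1,V_2)$ is tangent to $Z_\theta$. For $z\in Z_\theta$ let $\cR^l(z)$ be the space of pairs of $l$-jets of such fields for which the tangency condition holds up to order $l$ at $z$. It is the kernel of a matrix which is smooth on $Z$. For $i\le l$ let $R^{i,l}(z)$ be its image under $(V_1,V_2)\mapsto j^iV_1$. These spaces are invariant along $\Lambda$. So $\cR^l$ and all $R^{i,l}$ are regular bundles over an open invariant set $\Omega_l$.

Fix a point $z^*=(x^*,y^*)$ with a dense orbit, in the set given by Lemma~\ref{lemma_char}. Let $\fg$ be the Lie algebra of the first components $V_1$ of formal symmetries at $z^*$. The spaces $\cR^l(z^*)$ form an inverse system of finite dimensional spaces. Therefore, for each $i$,
\begin{equation}
\label{eq_ML}
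R^{i,l}(z^*)=j^i\fg\quad\text{for all sufficiently large }l.
\end{equation}

\begin{lemma}
\label{lemma_finite}
The Lie algebra $\fg$ is finite dimensional.
\end{lemma}

\begin{lemma}
\label{lemma_trans}
The values of the elements of $\fg$ at $x^*$ fill $T_{x^*}\cG$.
\end{lemma}

We finish the proof of the theorem first and then return to these lemmas.

\subsection{Integration of formal symmetries}
Choose $m$ such that $j^m$ is injective on $\fg$, and then $l\ge m+2$ such that~\eqref{eq_ML} holds from $l$ on for all $i\le m+2$. On $\Omega=\Omega_l\cap\Omega_{l+1}$ we have $R^{i,l}=R^{i,l+1}$ for $i\le m+2$; denote this bundle by $R^i$. The projections $R^{m+2}\to R^{m+1}\to R^m$ are isomorphisms, and $R^0=T\cG$ by Lemma~\ref{lemma_trans}.

Recall the Spencer operator. For a field of jets $\xi=(\xi_\alpha)$ and a vector $v$ it is given by
$$
(\mathsf D_v\xi)_\alpha=\partial_v\xi_\alpha-\sum_i v^i\xi_{\alpha+e_i}.
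$$
It lowers the order by one, satisfies $\mathsf D^2=0$, and vanishes exactly on the jets of actual vector fields. If $\xi$ is a regular section of $\cR^{l+1}$ and $v\in\cD$, then $\mathsf D_v\xi\in\cR^l$. To see this, differentiate the equations of $\cR^l$ along $v$ and subtract the corresponding equations of $\cR^{l+1}$. We now project this statement to the first component.

If $v\in K_2$, then $Dp_1v=0$ and $\mathsf D_v=\partial_v$. So by Lemma~\ref{lemma_descent} each $R^i$ is a smooth bundle over $p_1(\Omega)$. For general $v$ we get that $\mathsf D$ takes sections of $R^{i+1}$ to leafwise 1-forms with values in $R^i$, for $i=m,m+1$. Thus $\mathsf D$ is a connection on $R^{m+2}\simeq R^{m+1}\simeq R^m$ along $\cG$, and it is flat because $\mathsf D^2=0$. Its parallel sections are the vector fields on the leaves whose jets lie in $R^{m+1}$, or equivalently in $R^{m+2}$.

These fields form a locally constant sheaf on each leaf and are determined by their $m$-jets. The sheaf is transitive, contains $X_1$, and commutes with $X_1$. The bracket of two elements of $R^{m+2}$ lies in $R^{m+1}$ along the orbit of $z^*$, because $\fg$ is a Lie algebra. By continuity this holds everywhere, so we have a sheaf of Lie algebras. Hence $\phi_1^t$ is leafwise homogeneous. \qed

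\begin{proof}[Proof of Lemma~\ref{lemma_finite}]
All identities in this proof are identities of formal power series at $z^*$. For a formal symmetry the tangency condition reads
$$
\partial_x\Phi\cdot V_1(x)=V_2''(y)-\partial_{y'}\Phi\cdot V_2'(y)\quad\text{on }Z_\theta.
$$
If $c$ is a smooth section of $C_2$, then $(0,c)$ is tangent to $Z_\theta$ to infinite order. So the condition still holds after we replace $V_2$ by its component $\bar V_2$ in a fixed smooth complement of $C_2$.

Apply $\partial_{y'}^\alpha$, $|\alpha|\le k$, to the condition. Since $C_1=0$, we can solve for $V_1(x)$ as a linear function of $j^k\bar V_2(y)$, with coefficients which are smooth on $Z_\theta$. Symmetrically, $\bar V_2(y)$ is a linear function of $j^kV_1(x)$. Both projections are submersions, so further differentiation gives, for all $i$,
\begin{equation}
\label{eq_reflect}
j^iV_1(x)=A_i(z)\,j^{i+k}\bar V_2(y),\qquad j^i\bar V_2(y)=B_i(z)\,j^{i+k}V_1(x).
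\end{equation}

Let $\mathcal Y$ consist of $X$ and of frames of $K_1$ and $K_2$. For $Y_1,\dots,Y_n\in\mathcal Y$ consider the formal map
$$
\Xi_n(\tau_1,\dots,\tau_n)=\exp(\tau_nY_n)\circ\dots\circ\exp(\tau_1Y_1)(z^*).
$$
The jets of $V_1$ are constant along $K_2$ and $X$, and those of $\bar V_2$ are constant along $K_1$. By~\eqref{eq_reflect}, if $j^{i+2k}V_1\circ\Xi_{n-1}=0$, then $j^iV_1\circ\Xi_n=0$. Hence $j^{2kn}V_1(x^*)=0$ implies $V_1\circ\Xi_n=0$.

Choose $\Xi=\Xi_n$ for which the rank of $D\Xi$ over the field of fractions of $\R[[\tau]]$ is as large as possible. For $Y\in\mathcal Y$ the vector $Y\circ\Xi$ lies in the image of $D\Xi$, since otherwise appending $Y$ would increase the rank. In other words, $Y$ is $\Xi$-related to a vector field with coefficients in the field of fractions. The same is then true for all iterated brackets, and these span $T_{z^*}Z_\theta$. So $D\Xi$ is onto.

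By the chain rule, if a formal series vanishes on $\Xi$, then so do its first derivatives. By induction so do all its derivatives, and the series is zero. Therefore $j^{2kn}$ is injective on $\fg$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma_trans}]
Fix $l\ge1$. For $z=(x,y,\theta)\in Z$ let $\sigma(z)$ be the $l$-jet at the origin of the translated submanifold $Z_\theta-(x,y)$. Consider pairs of $l$-jets of diffeomorphisms of the $x$-space and of the $y$-space which fix the origin and preserve $X_1$ and $X_2$. They form a real algebraic group, which acts algebraically on jets of submanifolds. So the orbit $\mathcal O$ of $\sigma(z^*)$ is a locally closed submanifold.

By invariance $\sigma(z)\in\mathcal O$ when $z$ is on the orbit of $z^*$. By density this is true for all $z\in\Lambda$ near $z^*$. Differentiating, we find that $D\sigma(z^*)v$ is tangent to $\mathcal O$ for every $v\in\cD(z^*)$. But $D\sigma(z^*)v$ is the variation of the $l$-jet of $Z_\theta$ under the constant vector field $-v$. So it is also the variation under a pair $(V_1,V_2)$ which vanishes at $z^*$ and commutes with $X_1$ and $X_2$. Then $v+(V_1,V_2)$ belongs to $\cR^l(z^*)$ and has value $v$. Now apply~\eqref{eq_ML}.
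\end{proof}

\section{Proofs of Theorems~\ref{thm_slide} and~\ref{thm_nonres} and of the corollaries}
\label{sec_app}

\begin{proof}[Proof of Theorem~\ref{thm_slide}]
Let $Y$ be a smooth vector field tangent to $\cF$, with compact support in the domain of $\cF$. For small $s$ the flow $\phi_s^t$ of $X_s=X+sY$ is a transitive Anosov flow. It preserves $\cF$ and is nowhere tangent to it.

Let $\gamma_s$ be the continuation of a periodic orbit and let $P(s)$ be its period. Let $\alpha_s$ be the invariant 1-form with $\alpha_s(X_s)=1$ which vanishes on the stable and unstable bundles of $\phi_s^t$. If $\gamma_s$ meets the support of $Y$, then $T\cF$ is an invariant bundle over $\gamma_s$ which does not contain $X_s$. Since $1$ is a simple eigenvalue of $D\phi_s^{P(s)}$, this bundle lies in $\ker\alpha_s$. So in all cases the variational equation gives
$$
P'(s)=-\int_{\gamma_s}\alpha_s(Y)\,dt=0.
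$$
By structural stability and the Livshits theorem, $\phi_s^t$ is conjugate to $\phi^t$.

It remains to choose $Y$. Take a periodic point $p$, of period $P$, in the domain of $\cF$. Near $p$ there is a flow box with coordinates $(t,\xi,\eta)$ in which $X=\partial_t$ and $T\cF$ is spanned by $\partial_\xi$. Let $Y=\chi(t)Y_0(\xi,\eta)$, where $\chi$ is a bump function with integral $1$ and $Y_0=(B\xi)\cdot\partial_\xi$ near the origin. Then the trace of $D\phi_s^P$ on the orbit of $p$ is $\tr(Ae^{sB})$ plus a constant, where $A=D\phi^P|_{T_p\cF}$.

Choose $B$ so that this analytic function of $s$ is not constant. For small $s\ne0$ its value differs from the traces on the finitely many orbits of $\phi^t$ of period $P$. Hence the flows are not $C^1$ conjugate.

If $\dim\cF\ge2$, we can take $\tr B=0$. Indeed, if $A$ is not scalar we can arrange $\tr(AB)\ne0$, and otherwise we take $B=\operatorname{diag}(1,-1,0,\dots,0)$. After a change of the coordinate $\xi_1$ the invariant volume is $dt\,d\xi\,d\eta$, and $Y_0$ can be chosen divergence free.
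\end{proof}

The remaining proofs use the {\it Levi form}
$$
\cL\colon K_1\otimes K_2\to T/(K_1\oplus K_2)\simeq TM_1/K_1,
$$
which is induced by the bracket. It is regular and invariant on all of $\Lambda$.

\begin{lemma}
\label{lemma_levi}
If $\cL\equiv0$, then the conclusion of Theorem~\ref{thm_nonres} holds with $T\cF_i=K_i$.
\end{lemma}

\begin{proof}
The bundle $K_1\oplus K_2$ is closed under brackets. By Lemma~\ref{lemma_descent}, each $K_i$ is tangent to a smooth foliation $\cF_i$ of $M_i$. If a local submersion $\theta$ defines $\cF_1$, then by the same lemma $\theta\circ h^{-1}$ is a smooth submersion which defines $\cF_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_nonres}]
Let $z\in\Lambda$ lie over $\gamma$ and let $P$ be its period. Extend $\cL$ and the bundles involved smoothly to a neighborhood of $z$ in $Z^u(z)$. By item~4 of the Graph Theorem, they are $F^P$-invariant to infinite order at $z$.

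Suppose that $\cL$ vanishes on $Z^u(z)$ to a finite order $j\ge0$ at $z$. Its leading Taylor term is a non-zero linear map
$$
\operatorname{Sym}^jT^u\otimes K_1\otimes K_2\to TM_1/K_1
$$
which commutes with $DF^P$. So the source and the target have a common eigenvalue, and this is a resonance.

Hence $\cL$ vanishes at $z$ to infinite order. For $z'\in\Lambda^u(z)$ the norm of $\cL(F^{-nP}z')$ then decays faster than any exponential, and invariance gives $\cL(z')=0$. The weak unstable leaf of $\gamma$ is dense, so $\cL\equiv0$ and Lemma~\ref{lemma_levi} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_local}]
One direction is Theorem~\ref{thm_slide}. For the other, note that the multipliers of the given orbit and of its continuation together form a non-resonant set. If there is no sliding foliation, then the foliation $\cF_1$ of Theorem~\ref{thm_nonres} is by points.
\end{proof}

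\begin{proof}[Proof of Corollary~\ref{cor_geod}]
In constant curvature $W^u$ is smooth. Theorem~\ref{thm_slide} applies, and the flows it produces are tame.

Conversely, let $\phi_1^t$ be the geodesic flow and assume that $k\ge1$. The restrictions of $E_1^s$ and $E_1^u$ to a fiber $S^{n-1}$ of the unit tangent bundle are isomorphic to $TS^{n-1}$. This bundle has non-zero Euler class, and so it has no proper non-zero subbundles. By~\eqref{eq_K}, $K_1$ is $E_1^s$, $E_1^u$ or $E_1^s\oplus E_1^u$.

The pull-back to $Z$ of the contact form $\alpha$ vanishes on $K_1$ along $\Lambda$, and $K_1$ is integrable on $Z$. Differentiating, we get $d\alpha|_{K_1}=0$. This excludes the third case.

Say $K_1=E_1^u$; the other case is symmetric. Then $\dim T^s=\dim E_1^s$, so $K_2=E_2^u$. Under $F^{-t}$, as $t\to+\infty$, the source of $\cL$ is contracted, while no non-zero vector of its target $TM_1/E_1^u$ tends to zero. Hence $\cL\equiv0$, and $E_1^u$ is smooth by Lemma~\ref{lemma_levi}. The flip $v\mapsto-v$ shows that $E_1^s$ is smooth as well.

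A closed negatively curved manifold with a smooth Anosov splitting is locally symmetric~\cite{BFL, BCG}. In odd dimension this means that its curvature is constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_diffeo}]
Add a constant to make the $\rho_i$ positive, and suspend $f_i$ with roof $\rho_i$. The suspensions are tame, and they are conjugate by the Livshits theorem. The moduli of the multipliers of an orbit of $f_i$ of period $m$ are within a factor $e^{\delta m}$ of those of $A^m$, where $\delta$ is small. So $\cL$ vanishes on all periodic orbits, and hence everywhere.

By Lemma~\ref{lemma_levi}, $K_1$ is smooth and integrable. Projecting it along the flow gives a smooth $f_1$-invariant foliation of dimension $k$. If $k=0$, then $h$ is smooth. If $k=n$, then the 1-form with kernel $K_1$ and value $1$ on $X_1$ is closed. The mapping torus has first Betti number one, so the periods of the flow are proportional to those of $f_1$. Then $\rho_1$ is cohomologous to a constant, contrary to our assumption.
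\end{proof}

\section{Proof of the Graph Theorem}
\label{sec_graph}

We first study the slices, where normal forms make the problem algebraic. Then we construct approximate equations for $\Lambda$ and assemble them with Whitney's extension theorem. Every statement about the unstable direction has a stable counterpart.

In this section a {\it chart} is a product $H\colon\R^{2k_u}\to W^u(z)$ of charts for the two flows, centered at a point $z\in\Lambda$, and $G$ is the product of the two groups. Charts again form a compact family. We write $B_r$ for the closed ball of radius $r$ about the origin. The letter $V$ denotes a finite dimensional $G$-invariant space of polynomials, with a fixed norm. Every polynomial lies in such a space.

Fix $0<\lambda<L$ such that, for $t\ge0$, the map $F^{-t}$ contracts unstable leaves by a factor $Ce^{-\lambda t}$, the same holds for $F^t$ and stable leaves, and $\|F^{\pm t}\|_{C^d}\le C_de^{dLt}$ for all $d\ge1$.

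\subsection{The slices}
Let $\Lambda_H=H^{-1}(\Lambda^u(z))$. This is the graph of a homeomorphism of $\R^{k_u}$ which depends continuously on $H$. Let $I(H)$ be the ideal of real polynomials which vanish on $\Lambda_H$, let $Z_H$ be its zero set, and put $I_V(H)=I(H)\cap V$.

\begin{lemma}
\label{lemma_slices}
\leavevmode
\begin{enumerate}
\item The space $I_V(H)$ has constant dimension and depends continuously on $H$. All the sets $Z_H$ are images of one of them under elements of a compact subset of $G$.
\item The set $Z_H$ is non-singular, and its projections to the two factors are submersions.
\item For each $V$ and $r>0$ there is a constant $C$ such that $\dist(P,I_V(H))\le C\sup_{\Lambda_H\cap B_r}|P|$ for all $H$ and all $P\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the centers of two charts lie on one weak unstable leaf of $\Lambda$, then their sets $\Lambda_H$ differ by an element of $G$. The dimension of $I_V(H)$ is upper semi-continuous, and every weak unstable leaf is dense. So this dimension is constant, and $I_V(H)$ is continuous.

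By density again, for any two charts the $G$-orbit of $I_V(H)$ in the Grassmannian lies in the closure of the orbit of $I_V(\tilde H)$. Orbits of real algebraic actions are locally closed. Hence there is only one orbit, and by compactness of the family of charts a compact subset of $G$ suffices. Take $V$ so large that $I_V(H_0)$ generates $I(H_0)$ for some $H_0$. Then each $I(H)$ contains a translate of $I(H_0)$, and the two are equal by constancy of the dimensions. This proves item~1.

Let $Z'_H\subset Z_H$ be a proper algebraic subset which is associated to $Z_H$ in a $G$-equivariant way. We claim that it is empty. If not, then by item~1 all the sets $Z'_H$ meet a fixed ball. Apply this to a chart centered at $F^tz$ and pull back by $F^{-t}$. As $t\to\infty$ we find that $0\in Z'_H$. This holds for all charts, so $\Lambda_H\subset Z'_H$, contrary to the definition of $Z_H$.

Apply the claim first to the singular set of $Z_H$, which is a proper algebraic subset~\cite[Section~3.3]{BCR}. Then apply it to the critical sets of the two projections. These are proper by Sard's theorem, because the projections are onto. This proves item~2.

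Given $H$, finitely many points of $\Lambda_H$ control the norm of $V/I_V(H)$, and the estimate persists for nearby charts. So item~3 holds for some large $r$. Pulling back by $F^{-t}$, with a fixed large $t$, gives it for any $r$.
\end{proof}

Put $Z^u(z)=H(Z_H)$ and $T^u(z)=T_zZ^u(z)$, and define $T^s$ and $T$ accordingly. By Lemma~\ref{lemma_slices} these bundles are continuous and invariant, and item~1 of the Graph Theorem holds. Next we prove a Markov type inequality. Its point is that the exponent $\kappa=L/\lambda$ does not depend on $d$.

\begin{lemma}
\label{lemma_markov}
Let $z\in\Lambda$, let $r$ be small, and let $\psi$ be a function on the ball $B(z,r)\subset M_1\times M_2$ with $\|\psi\|_{C^d}\le1$. Then
$$
\|d\psi|_{T(z)}\|\le C_d\,r^{-\kappa}\Big(\sup_{\Lambda\cap B(z,r)}|\psi|+r^d\Big).
$$
To estimate $d\psi|_{T^u(z)}$ it suffices to take the supremum over the $r$-neighborhood of $z$ in the unstable slice.
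\end{lemma}

\begin{proof}
Let $H$ and $\tilde H$ be charts centered at $z$ and $F^tz$, and let $g=H^{-1}\circ F^{-t}\circ\tilde H$. Choose $t$ so that $e^{-\lambda t}$ is a small fixed multiple of $r$. Then $H(g(B_1))$ lies in the $r$-neighborhood of $z$ in $W^u(z)$.

Let $P$ be the Taylor polynomial of $\psi\circ H$ of degree $d-1$. Then $P\circ g$ belongs to a space $V$ which depends only on $d$, and $|P\circ g|\le\sup|\psi|+Cr^d$ on $\Lambda_{\tilde H}\cap B_1$. By Lemma~\ref{lemma_slices} its derivative along $T_0Z_{\tilde H}$ obeys the same bound, up to a constant. Since $\|Dg(0)^{-1}\|\le Ce^{Lt}\le Cr^{-\kappa}$, the estimate on $T^u$ follows.

The stable direction is symmetric. Along $X$ use the Markov inequality for polynomials on an interval.
\end{proof}

Take $d>\kappa$ and let $r\to0$. We see that a smooth function which vanishes on an open subset of $\Lambda$ has zero derivative along $T$ there. The same holds for slices and $T^u$. Applying this repeatedly to partial derivatives gives item~4 of the Graph Theorem, and shows that item~3 follows from item~2.

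\subsection{From approximate equations to the submanifold}
Let $c$ be the codimension of $T$. Item~2 is deduced from the following proposition.

\begin{proposition}
\label{prop_eq}
For every $d\ge2$ there is a constant $C$ with the following property. For each $z\in\Lambda$ there is a map $\Psi_z$ to $\R^c$, polynomial of degree less than $d$ in exponential coordinates at $z$, such that its coefficients are bounded by $C$, the differential $D\Psi_z(z)$ has a right inverse of norm at most $C$, and
$$
|\Psi_z(z')|\le C\dist(z,z')^d\quad\text{for all }z'\in\Lambda\cap B(z,1/C).
$$
\end{proposition}

\begin{proof}[Proof of item~2]
Take $d>\kappa$. By Lemma~\ref{lemma_markov}, $\ker D\Psi_z(z)=T(z)$. Near $z_0\in\Lambda$ choose coordinates $(v,w)$ such that $T$ is transverse to the $w$-plane, $w\in\R^c$. By the implicit function theorem, for $z\in\Lambda$ near $z_0$ there is a polynomial $P_z$, with bounded degree and coefficients, such that
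$$
|w'-P_z(v')|\le C\dist(z,z')^d\quad\text{for }z'=(v',w')\in\Lambda.
$$
Using one value of $d$, we fix a compact neighborhood of $z_0$ in $\Lambda$ which is a Lipschitz graph $w=w(v)$ over a compact set. From now on $d$ is arbitrary.

If $\dist(z,\tilde z)\le r$, then $P_z-P_{\tilde z}=O(r^d)$ on $\Lambda\cap B(\tilde z,r)$. This function depends only on $v$, so Lemma~\ref{lemma_markov} bounds its whole gradient by $O(r^{d-\kappa})$ on $\Lambda\cap B(\tilde z,r/2)$. Repeating this argument we get
$$
\partial^\alpha(P_z-P_{\tilde z})(\tilde v)=O(r^{d-\kappa|\alpha|}).
$$
The same estimate, with $z=\tilde z$ and $r\to0$, compares the polynomials for two values of $d$. It shows that $w_\alpha(v)=\partial^\alpha P_z(v)$ does not depend on $d$ once $d>\kappa|\alpha|$. Given $j$, take $d>\kappa(j+1)$. Then, for $|\alpha|\le j$,
$$
w_\alpha(\tilde v)-\sum_{|\beta|\le j-|\alpha|}w_{\alpha+\beta}(v)\frac{(\tilde v-v)^\beta}{\beta!}=O(|\tilde v-v|^{j+1-|\alpha|}).
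$$
By Whitney's extension theorem~\cite{W}, a family $(w_\alpha)$ on a compact set which satisfies these estimates for all $j$ is the family of derivatives of a $C^\infty$ function. The graph $Z$ of this function contains $\Lambda$ near $z_0$, and $T_zZ=\ker D\Psi_z(z)=T(z)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_eq}}
The idea is that, after rescaling by the dynamics, a small piece of $\Lambda$ is almost the product of two slices. On a product, a function which is polynomial in each variable is a polynomial. We use this at every scale to correct an approximate equation.

Near each $z\in\Lambda$ choose coordinates $(u_z,s_z,t_1,t_2)$ on $M_1\times M_2$, uniformly bounded in $C^\infty$, with the following properties. First, $X_i=\partial/\partial t_i$. Second, the $u_z$-plane and the $s_z$-plane are the local unstable and stable manifolds of $z$, parametrized by charts $H^u_z$ and $H^s_z$. Now fix $z$; all estimates below are uniform in $z$. Put
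$$
U_n=u_{F^nz}\circ F^n,\qquad S_n=s_{F^{-n}z}\circ F^{-n},\qquad\tau=t_1-t_2.
$$
These functions are constant on local orbits of $F^t$, and so are all the functions $\psi$ below.

Fix a small $\eps>0$. For $\xi\in\Lambda_{H^u_{F^nz}}\cap B_\eps$ and $\zeta\in\Lambda_{H^s_{F^{-n}z}}\cap B_\eps$ let
$$
a=F^{-n}H^u_{F^nz}(\xi),\qquad b=F^nH^s_{F^{-n}z}(\zeta).
$$
Let $[a,b]$ be the point of $\Lambda$ on the local stable leaf of $a$ and the local weak unstable leaf of $b$. These points form a rectangle $\Pi_n$, parametrized by $(\xi,\zeta)$. As $n\to\infty$, the distance from $F^n[a,b]$ to $F^na$ tends to zero, and so does the distance from $F^{-n}[a,b]$ to $F^{-n}b$. Hence
\begin{equation}
\label{eq_product}
U_n=\xi+o(1),\qquad S_n=\zeta+o(1)\qquad\text{on }\Pi_n.
\end{equation}

A {\it row} of $\Pi_n$ is obtained by fixing $b$. Up to a short motion along the flow, a row lies in $W^u(b)$, and we read functions on it in the coordinate $F^{-n}\circ H^u_{F^nb}$. A {\it column} is obtained by fixing $a$, and we read functions on it in the coordinate $F^n\circ H^s_{F^{-n}a}$. Fix invariant spaces $V^u$ and $V^s$ of polynomials. We say that $\psi$ has {\it defect at most $\delta$} on $\Pi_n$ if it is within $\delta$ of an element of $V^u$ on each row, and within $\delta$ of an element of $V^s$ on each column.

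\begin{claim}
\label{claim}
There is a constant $C_0\ge1$, depending on $V^u$ and $V^s$, such that the following holds for every $\delta\in(0,1)$ and all $n\ge n(\delta)$. If $|\psi|\le1$ on $\Pi_n$ and $\psi$ has defect at most $\delta$, then there is $Q\in V^u\otimes V^s$ with $\|Q\|\le C_0$ and $|\psi-Q(U_n,S_n)|\le C_0\delta$ on $\Pi_n$.
\end{claim}

We postpone the proof of the claim and construct $\Psi_z$.

\smallskip
{\it Choice of constants.} Let $A=2Ld$, and choose an integer $D$ with $\lambda D\ge3A$. Let $V^u$ and $V^s$ contain all polynomials of degree less than $D$. We then choose, in this order, a large step $\ell$, a small amplitude $\sigma$, and a large starting time $n_0$. Put
$$
n_j=n_0+j\ell,\qquad\sigma_j=\sigma e^{-Aj\ell},\qquad\delta=e^{-A\ell}/C_0.
$$
For large $\ell$ we have $\Pi_{n_{j+1}}\subset\Pi_{n_j}$.

\smallskip
{\it The initial equations.} Let $H=H^u_{F^{n_0}z}$. By Lemma~\ref{lemma_slices} there are polynomials $P\in I(H)$, of bounded degree and norm, whose differentials at $0$ form an orthonormal basis of the annihilator of $T_0Z_H$. Choose polynomials $P'$ for the stable direction in the same way. Let $\psi_0$ be any one of the $c$ functions
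$$
P(U_{n_0}),\qquad P'(S_{n_0}),\qquad\tau.
$$
By~\eqref{eq_product}, and because $\Pi_{n_0}$ shrinks to $z$, we have $\sup_{\Pi_{n_0}}|\psi_0|\to0$ as $n_0\to\infty$.

\smallskip
{\it The iteration.} We construct $Q_j\in V^u\otimes V^s$ such that
\begin{equation}
\label{eq_iter}
\psi_{j+1}=\psi_j-Q_j(U_{n_j},S_{n_j}),\qquad\|Q_j\|\le C_0\sigma_j,\qquad\sup_{\Pi_{n_j}}|\psi_j|\le\sigma_j.
\end{equation}
Suppose that $\psi_j$ has been found. We estimate its defect on a row of $\Pi_{n_j}$, given by a point $b$; columns are symmetric.

Let $i<j$. Backward iterates are bounded in $C^\infty$ along unstable leaves. So in the coordinate $F^{-n_i}\circ H^u_{F^{n_i}b}$ the function $Q_i(U_{n_i},S_{n_i})$ has $C^D$ norm at most $C\sigma_i$, where $C$ does not depend on $\ell$, $\sigma$ or $n_0$. In this coordinate our row lies in a ball of radius $Ce^{-\lambda(j-i)\ell}$ about the origin. So on the row the function is within $C\sigma_ie^{-\lambda D(j-i)\ell}$ of its Taylor polynomial of degree $D-1$. The change to the coordinate of time $n_j$ belongs to $G$, so this polynomial stays in $V^u$. Hence the corrections have total defect at most
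$$
C\sum_{i<j}\sigma_ie^{-3A(j-i)\ell}\le2C\sigma_je^{-2A\ell}\le\tfrac12\delta\sigma_j,
$$
provided that $\ell$ is large.

By the same argument the defect of $\psi_0$ is at most $Ce^{-3Aj\ell}$. This is smaller than $\frac12\delta\sigma_j$ for all $j\ge j_0$, where $j_0$ does not depend on $n_0$. For $j<j_0$ we compare $\psi_0$ with the zero polynomial and take $n_0$ large.

Thus $\psi_j/\sigma_j$ has defect at most $\delta$. The claim gives $Q_j$ with $|\psi_{j+1}|\le C_0\delta\sigma_j=\sigma_{j+1}$ on $\Pi_{n_j}$. This proves~\eqref{eq_iter}.

\smallskip
{\it The limit.} Let $r_j=\eps'e^{-Ln_j}$, where $\eps'$ is small. The stable and weak unstable foliations of both flows are uniformly transverse. Hence every point of $\Lambda\cap B(z,r_j)$ lies on the local orbit of a point of $\Pi_{n_j}$, and so $|\psi_j|\le\sigma_j$ there.

For $i\le j$ the function $Q_i(U_{n_i},S_{n_i})$ is defined on $B(z,r_j)$, and its $C^d$ norm is at most $C\sigma_ie^{dLn_i}\le C'e^{-dLi\ell}$. Here $C'$ depends on $n_0$, which is now fixed. So the functions $\psi_j$ are uniformly bounded in $C^d(B(z,r_j))$. Their Taylor polynomials at $z$ of degree $d-1$ converge to a polynomial $\psi_\infty$, with error $O(r_j^d)$. It follows that $\psi_\infty=O(r_j^d)$ on $\Lambda\cap B(z,r_j)$ for all $j$. The ratio $r_j/r_{j+1}$ is constant, so this is the required estimate. Let $\Psi_z$ be the map whose components are the $c$ polynomials $\psi_\infty$.

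\smallskip
{\it The rank.} The components of $dU_{n_0}$, $dS_{n_0}$ and $d\tau$ at $z$ form a basis of the annihilator of $X$. In this basis the $c$ covectors $d\psi_0(z)$ are orthonormal, while $dU_{n_i}(z)$ and $dS_{n_i}(z)$ have norm at most $Ce^{Li\ell}$. So in this basis
$$
\|d\psi_\infty(z)-d\psi_0(z)\|\le C\sum_{i\ge0}\sigma_ie^{Li\ell}\le C\sigma,
$$
with $C$ independent of $\sigma$ and $n_0$. If $\sigma$ was chosen small, then $D\Psi_z(z)$ has a bounded right inverse. \qed

\medskip
We are left with the claim.

\begin{proof}[Proof of Claim~\ref{claim}]
Write $H=H^u_{F^nz}$ and $H_b=H^u_{F^nb}$. In its own coordinate, the row of $b$ contains the intersection of $\Lambda_{H_b}$ with a ball of a fixed radius. So by item~3 of Lemma~\ref{lemma_slices} the polynomial which approximates $\psi$ on this row can be taken of bounded norm.

The centers of $H$ and $H_b$ are $o(1)$ apart. By compactness of the family of charts, $H_b$ is $o(1)$ close to $H\circ g$, with $g$ in a compact subset of $G$. The point of the row with parameter $\xi$ then has coordinate $g^{-1}(\xi)+o(1)$. Hence, for large $n$ and each $\zeta$, the function $\xi\mapsto\psi(\xi,\zeta)$ is within $2\delta$ of an element of $V^u$. The same holds for columns.

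Choose points $\xi_i\in\Lambda_H\cap B_\eps$ which maximize the absolute value of the determinant of the values of a basis of $V^u/I_{V^u}(H)$. The corresponding Lagrange polynomials $P_i$ are bounded by $1$ on $\Lambda_H\cap B_\eps$. By Lemma~\ref{lemma_slices} they can be taken of bounded norm in $V^u$. Choose $\zeta_j$ and $P'_j\in V^s$ in the same way. Then
$$
\psi(\xi,\zeta)=\sum_i\psi(\xi_i,\zeta)P_i(\xi)+O(\delta)=\sum_{i,j}\psi(\xi_i,\zeta_j)P_i(\xi)P'_j(\zeta)+O(\delta).
$$
Let $Q$ be the double sum. It has bounded norm, so by~\eqref{eq_product} we can replace $(\xi,\zeta)$ by $(U_n,S_n)$ when $n$ is large.
\end{proof}

\end{document}
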